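\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Extension-orthogonal components and irreducible products}
\author{Claude}
\date{Autonomous unpublished manuscript}

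\begin{abstract}
We study products of simple modules over quiver Hecke algebras of Dynkin type. These modules are labelled by the irreducible components of the module varieties of the preprojective algebra. We prove the conjecture of Geiss and Schr\"oer that the product is simple whenever $\Ext^1$ vanishes on a product of dense open subsets of the two components. Neither component is assumed to be rigid. As consequences we obtain an irreducibility criterion for parabolic induction for $p$-adic general linear groups, and a multiplication rule for families of modules of any rank in Grassmannian cluster categories.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the question of when a product of two dual canonical basis elements is again a basis element. For Pl\"ucker coordinates, this happens exactly when their labels are noncrossing, \cite{LNT03}, that is, when the corresponding rank one modules of the Grassmannian cluster category have no extensions, \cite{JKS16}. The same vanishing produces cluster-tilting objects from Postnikov diagrams, \cite{BKM16}, and from orbifold diagrams, \cite{BPV}. Modules of higher rank come in families, and one would like to know what the vanishing of extensions says about them.

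The natural setting is the preprojective algebra $\Pi$ of a Dynkin diagram. Every irreducible component $Z$ of a module variety of $\Pi$ labels a dual canonical basis element, or equivalently a simple module $L(Z)$ over a quiver Hecke algebra. Berenstein and Zelevinsky \cite{BZ93} proposed that quasi-commuting basis elements are multiplicative, and Leclerc \cite{Lec03} found counterexamples. Geiss and Schr\"oer interpreted these examples in terms of $\Pi$-modules. They conjectured that $L(Z)\circ L(Z')$ is simple if there are dense open subsets $U\subseteq Z$ and $U'\subseteq Z'$ with
\[
\Ext^1_\Pi(X,X')=0\qquad\text{for all }X\in U\text{ and }X'\in U',
\]
see \cite[\S5]{GS05} and \cite[\S3]{LM}. The analogue for the dual semicanonical basis was proved in \cite{GLS05}. The cases of the conjecture that we know of in the literature have a rigid factor. Cluster monomials are treated in \cite{KKKO18}. In type $A$, Lapid and M\'inguez handle several classes of rigid components in \cite{LM,LM26}, and Droschl \cite{Dro} handles all of them. These results use that a rigid component gives a real module, whose product with any simple module has a simple socle. This tool is not available for non-rigid components.

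Our main result, Theorem~\ref{thm:main}, is that the conjecture holds for all components and in all types $A$, $D$, $E$.

The proof goes as follows. We attach a polytope to every component, and show in Sections~\ref{sec:poly} and~\ref{sec:klr} that it is also the Newton polytope of the character of $L(Z)$. In Section~\ref{sec:stab} we construct a stability condition $\theta$ from iterated extensions of modules in $U$ and $U'$. It selects a face of each of the two polytopes. The $\theta$-stable factors of the modules in $U$ and $U'$ move in families, and a computation of degrees on these families shows that the two faces span independent directions (Proposition~\ref{prop:indep}). An argument with $R$-matrices then forces every simple quotient of $L(Z)\circ L(Z')$ to contain one and the same vertex.

Several ideas are borrowed. Flags are treated as submodules in the spirit of \cite{GLS12}, and our polytopes refine those of \cite{BKT14,TW16}. Their comparison is modelled on the valuative independence of theta functions \cite{CMMM} and on the questions in \cite{Fei}. The use of Chern classes for general modules follows \cite{CB96}. Vanishing cycles were applied to pole orders in \cite{Dro}.

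\subsection*{Conventions}
We work over $\C$. We fix a simply laced Dynkin diagram with vertices $1,\dots,\ell$, simple roots $\alpha_i$ and Cartan form $(-,-)$, and we put $\beta\cdot\beta'=\sum_i\beta_i\beta_i'$. Modules over $\Pi$ and over quiver Hecke algebras are finite dimensional. For the latter we consider graded modules and ignore grading shifts.

\section{Flags of preprojective modules}\label{sec:flags}

Here we regard filtrations of $\Pi$-modules as graded modules and collect their homological properties.

The algebra $\Pi$ is generated by idempotents $e_i$ and the arrows $h\colon s(h)\to t(h)$ of the double quiver, subject to $\sum_h\sgn(h)\bar hh=0$, where $\sgn(\bar h)=-\sgn(h)$. Let $\Lambda_\beta$ be the variety of $\Pi$-modules of dimension vector $\beta$, with base change group $G_\beta$. By a \emph{component} we mean an irreducible component of some $\Lambda_\beta$. It has dimension $\dim G_\beta-\frac12(\beta,\beta)$, \cite{Lus91}. For $X\in\Lambda_\beta$ and $X'\in\Lambda_{\beta'}$ we have, by \cite{CB00},
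\begin{equation}\label{eq:CB}
\dim\Ext^1_\Pi(X,X')=\dim\Hom_\Pi(X,X')+\dim\Hom_\Pi(X',X)-(\beta,\beta').
\end{equation}

\begin{defin}
Two components $Z,Z'$ are \emph{generically orthogonal} if $\Ext^1_\Pi(X,X')=0$ for some $X\in Z$ and $X'\in Z'$. They are \emph{orthogonal} if there are dense open subsets $U\subseteq Z$ and $U'\subseteq Z'$ such that this holds for all $(X,X')\in U\times U'$.
\end{defin}

In either case the direct sums $X\oplus X'$ are dense in a component, written $Z\oplus Z'$, \cite{CBS02}.

\begin{ex}\label{ex:leclerc}
In type $A_5$ and dimension vector $(1,2,2,2,1)$ there is a component $Z$ which is the closure of a one-parameter family of orbits. Distinct members of the family have no extensions, but every member has self-extensions, \cite{GS05}. So $Z$ is generically orthogonal to itself without being orthogonal to itself. The module $L(Z)\circ L(Z)$ is not simple, \cite{Lec03}.
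\end{ex}

Fix an integer $m\geq2$ which is at least the Loewy length of $\Pi$. We grade the polynomial ring $\Pi[\ve]$ by $\deg\ve=1$, $\deg h=0$ if $t(h)<s(h)$, and $\deg h=-1$ otherwise. All graded modules have finite dimensional homogeneous parts. Let $\A$ be the category of graded $\Pi[\ve]$-modules concentrated in degrees $1,\dots,m-1$. It is the module category of a finite dimensional algebra. A $\Pi$-module $X$ gives a graded module $X[\ve^{\pm1}]$, with a copy of $X$ in each degree.

\begin{defin}
A \emph{flag} of $X$ is a graded submodule $Y\subseteq X[\ve^{\pm1}]$ with $Y_p=0$ for $p\le0$ and $Y_p=X$ for $p\geq m$. We put $Y^\vee=X[\ve^{\pm1}]/Y$. The \emph{type} of $Y$ is the tuple $a$ with $a_{p,i}=\dim e_iY_p/e_iY_{p-1}$.
\end{defin}

We order the pairs $k=(p,i)$, $1\le p\le m$, lexicographically and write $i_k=i$. A flag of type $a$ is the same as an increasing filtration of $X$ whose $k$-th layer is a sum of $a_k$ copies of the simple module at $i_k$. These filtrations form a projective variety $\Fl_a(X)$. We write $a\geq b$ if $\sum_{q\le p}a_{q,i}\geq\sum_{q\le p}b_{q,i}$ for all $p,i$.

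The socle series is a flag, and flags are closed under sums and intersections. Hence $X$ has a largest flag $Y_{\max}(X)$ and a smallest flag $Y_{\min}(X)$, of types $a_{\max}(X)$ and $a_{\min}(X)$. The quotient of two nested flags lies in $\A$, and we identify its dimension vector with the difference of the types.

For graded modules $M,N$ consider the complex of graded linear maps
\[
D(M,N)\colon\quad\bigoplus_i\Hom(e_iM,e_iN)_0\to\bigoplus_h\Hom(e_{s(h)}M,e_{t(h)}N)_{\deg h}\to\bigoplus_i\Hom(e_iM,e_iN)_{-1},
\]
with $d^0f=(hf-fh)_h$ and $d^1\eta=\sum_h\sgn(h)(\bar h\eta_h+\eta_{\bar h}h)$. The rule $f\mapsto\ve f-f\ve$ is a chain map $D(M,N)\to D(M,N(1))$. Let $K(M,N)$ be its kernel, and $C(M,N)$ its total complex, in degrees $0,\dots,3$.

The functor $C$ is exact in both variables, and $H^0C(M,N)=\Hom(M,N)$. For $M,N\in\A$ the trace pairing gives
\begin{equation}\label{eq:CY}
H^jC(M,N)^*\cong H^{3-j}C(N,M).
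\end{equation}
A flag $Y$ is free over $\C[\ve]$. So $K(Y,-)$ is exact, and $K(Y,N)$ is quasi-isomorphic to $C(Y,N)$. We denote its cohomology by $H^j(Y,N)$ and its $1$-cocycles by $Z^1(Y,N)$. The space $H^1(Y,N)$ classifies extensions of $Y$ by $N$.

\begin{lemma}\label{lem:K}
Let $Y,Y'$ be flags of $X,X'$, of types $a,a'$.
\begin{enumerate}
\item If $N_p=0$ for $p\le0$, then $H^2(Y,N)^*\cong\Hom(N,Y^\vee)$. This space is zero if $Y=Y_{\max}(X)$.
\item The Euler characteristic of $K(Y,Y')$ is
\[
\langle a,a'\rangle=\sum_ka_ka_k'+\sum_{l<k}(\alpha_{i_k},\alpha_{i_l})\,a_ka_l'.
\]
For $N\in\A$ of dimension vector $e$, that of $K(Y,N)$ is a bilinear function $\langle a,e\rangle$.
\item There is an exact sequence, natural for inclusions of flags,
\[
H^1(Y',Y)\to\Ext^1_\Pi(X',X)\to H^1(Y,Y')^*\to H^2(Y',Y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ be a free generator of $Y$ of degree $p$. The $\ve$-linear maps $\C[\ve]y\to N$ of degree $c$ form the space $N_{p+c}$. The $\ve$-linear maps $N\to\C[\ve^{\pm1}]y/\C[\ve]y$ of degree $-c-1$ form its dual. So the residue of the trace identifies the dual of $K(Y,N)$ with $K(N,Y^\vee)$, read backwards. The image of a map $N\to Y^\vee$ has the form $Y''/Y$ for a flag $Y''$. This proves (1), and (2) follows by counting generators.

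For (3), apply $K(Y',-)$ to $0\to Y\to X[\ve^{\pm1}]\to Y^\vee\to0$. The middle term is the usual complex computing $\Hom_\Pi(X',X)$ and $\Ext^1_\Pi(X',X)$.
\end{proof}

Let $\theta$ be a rational linear form on the dimension vectors of $\A$. We evaluate it on a flag, or on its type, by keeping the degrees $1,\dots,m-1$. A module $N\in\A$ is \emph{semistable} if $\theta(N)=0$ and $\theta\le0$ on its submodules. The semistable modules form an abelian category, whose simple objects are called \emph{stable}.

\begin{defin}
A flag of $X$ is \emph{$\theta$-maximal} if it maximises $\theta$. Such flags are closed under sums and intersections. Let $Y^+$ and $Y^-$ be the largest and the smallest of them. The module $W(X)=Y^+/Y^-$ is semistable, and we call its stable composition factors the \emph{$\theta$-factors} of $X$.
\end{defin}

Let $Y$ be $\theta$-maximal. A quotient of $Y$ in $\A$ has $\theta\geq0$, with equality only if it is a quotient of $Y/Y^-$. A submodule of $Y^\vee$ in $\A$ has $\theta\le0$, with equality only if it lies in $Y^+/Y$. So for a semistable module $N$, and for a $\theta$-maximal flag $Y'$ of any module, Lemma~\ref{lem:K} gives
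\begin{equation}\label{eq:face}
H^0(Y,N)=\Hom(Y/Y^-,N),\qquad H^2(Y,N)^*=\Hom(N,Y^+/Y),\qquad H^2(Y^+,Y')=0.
\end{equation}

\section{The polytope of a component}\label{sec:poly}

We now let the module vary, and show that a component is determined by any one vertex of its polytope together with a form exposing that vertex.

For a component $Z\subseteq\Lambda_\beta$, choose a dense $G_\beta$-stable subset $Z^\circ\subseteq Z$, open in $\Lambda_\beta$, on which the set of types of flags and the Euler characteristics $\chi(\Fl_a(X))$ are constant.

\begin{defin}
For $X\in Z^\circ$, let $P(Z)$ be the convex hull of the types of the flags of $X$, and put $\rho_Z=\sum_a\chi(\Fl_a(X))\,t^a$. We write $F_\theta(Z)$ for the face of $P(Z)$ where $\theta$ is maximal, and $a^\pm(Z)$ for the types of $Y^\pm$.
\end{defin}

A vertex is the type of a single flag, so $P(Z)$ is the Newton polytope of $\rho_Z$. The vertices $a_{\max}(Z)$ and $a_{\min}(Z)$ are the string data of $Z$ for the two crystal structures of \cite{KS97}. Each of them therefore determines $Z$.

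Fix a free graded $\C[\ve]$-module with generators given by a type $a$. Let $\Y_a$ be the variety of $\Pi$-actions making it a flag. It is the zero set of a quadratic map $K^1(Y,Y)\to K^2(Y,Y)$, whose derivative at $Y$ is $d^1$. A parabolic subgroup $P\subseteq G_\beta$ of dimension $\dim K^0(Y,Y)$ acts on $\Y_a$. The proper map $G_\beta\times^P\Y_a\to\Lambda_\beta$ has fibres $\Fl_a(X)$.

\begin{lemma}\label{lem:through}
Every $\Pi$-module $X$ lies in a component $Z$ with $a_{\max}(Z)=a_{\max}(X)$.
\end{lemma}

\begin{proof}
Put $a=a_{\max}(X)$. Every irreducible component of $G_\beta\times^P\Y_a$ has dimension at least $\dim G_\beta-\langle a,a\rangle=\dim\Lambda_\beta$. The modules all of whose flags have type $\le a$ form an open neighbourhood of $X$, over which the map to $\Lambda_\beta$ is injective. So an irreducible component through the flag $Y_{\max}(X)$ maps onto the required $Z$.
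\end{proof}

Given $\theta$, let $\Y^+(Z)\subseteq\Y_{a^+(Z)}$ be the preimage of $Z^\circ$. Its points are the flags $Y^+$ of the modules in $Z^\circ$.

\begin{lemma}\label{lem:smooth}
The variety $\Y^+(Z)$ is smooth and irreducible, with tangent space $Z^1(Y,Y)$ at $Y$. If $f\colon Y\to N$ is a surjection onto a semistable module, then $f_*\colon Z^1(Y,Y)\to Z^1(Y,N)$ is surjective.
\end{lemma}

\begin{proof}
By \eqref{eq:face} we have $H^2(Y,Y)=0$ and $H^2(Y,\ker f)=0$. The first equality gives smoothness and the second gives surjectivity. The map $G_\beta\times^P\Y^+(Z)\to Z^\circ$ is a proper bijection and $P$ is connected, which gives irreducibility.
\end{proof}

We need moduli of framed modules. Fix a dimension vector $e\neq0$ with $\theta(e)=0$, and a finite set of generators, each with a vertex and a degree. Consider semistable modules $N$ of dimension vector $e$, with an element of $N$ of the right vertex and degree for each generator, such that no proper semistable submodule contains all these elements. They are the stable modules of dimension vector $(1,e)$ over a one-point extension, for the form
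\[
(c,e')\mapsto\theta(e')-\eta|e'|+c\eta|e|
\]
with $\eta>0$ small, and there are no strictly semistable ones. By \cite{Kin94} they have a fine projective moduli space $\Q$, with universal module $\N$.

\begin{prop}\label{prop:vertex}
Let $Z,Z'\subseteq\Lambda_\beta$ be components with $a^+(Z)=a^+(Z')$ for some $\theta$. Then $Z=Z'$.
\end{prop}

\begin{proof}
We first show that $a^-(Z)=a^-(Z')$. Let $e$ and $e'$ be the dimension vectors of $W$ for the two components. By symmetry it is enough to show $e\le e'$, and we may assume $e\neq0$.

Form $\Q$ using the free generators of type $a^+(Z)$, so that a framing is an element $f\in K^0(Y,N)$. Let $Y$ be a point of $\Y^+(Z)$ or of $\Y^+(Z')$. The terms of the complex of vector bundles $K(Y,\N)$ on $\Q$ do not depend on $Y$, and $d^1$ is surjective by \eqref{eq:face}. So $\mathcal V_Y=\ker d^1$ is a vector bundle whose Chern classes do not depend on $Y$. It has the section $s_Y=d^0f$.

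A zero of $s_Y$ is a homomorphism $f\colon Y\to N$. Its image is semistable, so $f$ is surjective, and it factors through $W$. Thus $s_Y$ has exactly one zero if $Y\in\Y^+(Z)$. If $s_Y$ has a zero for some $Y\in\Y^+(Z')$, then $e\le e'$.

The variety of pairs $(Y,q)\in\Y^+(Z)\times\Q$ with $s_Y(q)=0$ surjects onto $\Y^+(Z)$. The tangent spaces of its fibres over $\Q$ lie in $\ker f_*$. By Lemma~\ref{lem:smooth} these fibres have dimension at most $\dim\Y^+(Z)-\rank\mathcal V_Y$. So some irreducible component has an image with closure $\Q_0$ of dimension at least $\rank\mathcal V_Y$. For a suitable $Y$, the section $s_Y$ has exactly one zero on $\Q_0$. Hence $\dim\Q_0=\rank\mathcal V_Y$, and the top Chern class has positive degree on $\Q_0$, \cite[\S14.1]{Ful}. It follows that $s_{Y'}$ has a zero for every $Y'\in\Y^+(Z')$, as required.

Now replace $\theta$ by $e\mapsto\theta(e)-t|e|$ and let $t$ increase from $0$. At each of the finitely many critical values of $t$, the maximiser changes from $Y^+$ to $Y^-$. By the above, the types for $Z$ and $Z'$ remain equal. For large $t$ we obtain $a_{\min}(Z)=a_{\min}(Z')$.
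\end{proof}

\section{Simple modules over quiver Hecke algebras}\label{sec:klr}

In this section we match polytopes with characters and use them to control the poles of $R$-matrices.

Let $R(\beta)$ be the quiver Hecke algebra, \cite{KL09,Rou08}. It has generators $e(\nu)$, $x_j$, $\tau_j$, and polynomials $Q_{ij}(u,v)=\pm(u-v)^{-(\alpha_i,\alpha_j)}$ for $i\neq j$. We follow the conventions of \cite{KKKO18}. The elements $\tau_\sigma$, for permutations $\sigma$, form a basis over the subalgebra generated by the $e(\nu)$ and $x_j$. Changing the reduced word for $\sigma$ changes $\tau_\sigma$ by \emph{shorter terms}, that is, by terms $\tau_{\sigma'}f(x)$ with $\sigma'<\sigma$. Simple modules are self-dual, and $(M\circ N)^*\cong N^*\circ M^*$, \cite{LV11}.

\subsection{Exponents}
A type $a$ gives a word whose $k$-th \emph{block} consists of $a_k$ letters $i_k$. Let $e(a)$ be its idempotent. The $x_j$ and the crossings inside the blocks generate a tensor product $NH_a\subseteq e(a)R(\beta)e(a)$ of nil Hecke algebras. This algebra has a unique graded simple module. Its dimension is $a!=\prod_ka_k!$, and polynomials of positive degree which are symmetric in each block act on it by zero. We put
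\[
\ch M=\sum_a\frac{\dim e(a)M}{a!}\,t^a,
\]
and call $a$ an \emph{exponent} of $M$ if $e(a)M\neq0$.

The space $e(b)(M\circ N)$ is the direct sum of the \emph{pieces} $B_{a,a'}$ with $a+a'=b$. Here $B_{a,a'}$ is spanned by the $\tau_w(e(a)M\otimes e(a')N)$, for the shuffles $w$ placing $a_k$ strands of $M$ in block $k$. In particular $\ch(M\circ N)=\ch M\cdot\ch N$.

We use the following construction twice. Let $\sigma$ take the word of $a$ to the word of $b$. Represent the blocks by consecutive intervals of the real line. Give each strand $s$ an initial position $p_s$ and a final position $q_s$, all distinct. Placing each strand at $\min(p_s,q_s)$ gives the word of a type $a^\uparrow$, and placing it at $\max(p_s,q_s)$ gives that of a type $a^\downarrow$. Then
\begin{equation}\label{eq:updown}
a^\uparrow+a^\downarrow=a+b,\qquad a^\uparrow\geq a.
\end{equation}
Two strands which have the same order at both ends keep it in both intermediate positions. Hence, modulo shorter terms, $\tau_\sigma e(a)$ factors through $e(a^\uparrow)$, and also through $e(a^\downarrow)$.

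\begin{prop}\label{prop:poly}
There is a bijection $Z\mapsto L(Z)$ from components to simple modules such that $P(Z)$ is the Newton polytope of $\ch L(Z)$. The coefficients at the vertices are equal to $1$.
\end{prop}

\begin{proof}
Let $\theta$ be injective on the types of dimension vector $\beta$. By Proposition~\ref{prop:vertex}, the $\rho_Z$ have distinct $\theta$-leading exponents. The dual semicanonical basis \cite{Lus00,GLS05} and the classes of simple modules \cite{KL09} are bases of the same space $U(\mathfrak n)_\beta^*$. The polynomials $\rho_Z$ and $\ch L$ both arise by evaluating these bases on the divided power monomials indexed by types. So they are two bases of the same space of polynomials.

Let $J\subseteq e(a)R(\beta)e(a)$ be the ideal of elements factoring through the $e(b)$ with $\theta(b)>\theta(a)$. If a permutation $\sigma$ from the word of $a$ to itself does not preserve the blocks, then $a^\uparrow\neq a$. By \eqref{eq:updown}, one of $a^\uparrow,a^\downarrow$ has a larger value of $\theta$ than $a$. By induction on length, $NH_a$ surjects onto $e(a)R(\beta)e(a)/J$. If a simple module $L$ has leading exponent $a$, then $e(a)L$ is a simple module over this quotient. So $L$ is determined by $a$, and the coefficient of $t^a$ is $1$.

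Both bases thus have distinct leading exponents for all such $\theta$. Consequently the Newton polytope of a linear combination of either basis contains the polytopes of all members occurring in it. Fix one $\theta$, and let $L(Z)$ be the simple module with the same leading exponent as $\rho_Z$. Each of $\rho_Z$ and $\ch L(Z)$ occurs in the expansion of the other, so their polytopes agree.
\end{proof}

The largest exponent of a simple module is its string datum. So this bijection is the usual one given by the crystal $B(\infty)$, \cite{KS97,LV11}.

\begin{lemma}\label{lem:gen}
Let $M=L(Z)$ and $N=L(Z')$, let $\theta$ be any form, and put $a^+=a^+(Z)$. Let $I$ be a quotient of $M\circ N$, and let $b$ be maximal among the exponents of $I$ in $F_\theta(Z)+F_\theta(Z')$. Then $e(b)I$ is the image of $B_{a^+,b-a^+}$. In particular $b-a^+\in F_\theta(Z')$.
\end{lemma}

\begin{proof}
Since $M$ is generated by $e(a^+)M$, the space $e(b)(M\circ N)$ is spanned by vectors $\tau_\sigma(u\otimes v)$ with $u\in e(a^+)M$. We use induction on the length of $\sigma$. Write $\sigma=w(\sigma_1\times\sigma_2)$ with $w$ a shuffle. Absorbing $\sigma_2$ into $v$, we may assume $\sigma_2=1$. Modulo shorter terms our vector is $\tau_w(\tau_{\sigma_1}u\otimes v)$, which lies in a piece $B_{a,a'}$. We may assume that this piece is nonzero and that $a\neq a^+$. Then $a\in F_\theta(Z)$ and $a'\in F_\theta(Z')$.

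Form $a^\uparrow$ and $a^\downarrow$ for $\sigma_1$. If one of them is not an exponent of $M$, then $\tau_{\sigma_1}u$ is a sum of shorter terms. Otherwise both lie in $F_\theta(Z)$ by \eqref{eq:updown}, and so $a^\uparrow=a^+$.

In that case, factor $\sigma$ through the position in which each strand $s$ of $M$ is at $\min(p_s,q_s)$ and each strand of $N$ is at its final place. No two strands cross twice, and the intermediate word is that of $a^++a'$. This type lies in $F_\theta(Z)+F_\theta(Z')$ and is larger than $b$, so it is not an exponent of $I$. Hence the image of our vector in $I$ is a sum of shorter terms.
\end{proof}

\subsection{Poles of $R$-matrices}
We recall some facts from \cite[\S1]{KKK18}. The intertwiners are $\varphi_je(\nu)=(\tau_j(x_j-x_{j+1})+1)e(\nu)$ if $\nu_j=\nu_{j+1}$, and $\varphi_je(\nu)=\tau_je(\nu)$ otherwise. They satisfy the braid relations and permute the $x_j$. The square $\varphi_j^2e(\nu)$ is $e(\nu)$ in the first case and $Q_{\nu_j\nu_{j+1}}(x_j,x_{j+1})e(\nu)$ in the second.

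Let $M$ and $N$ be modules over $R(\beta)$ and $R(\beta')$, and let $M_z=\C[z]\otimes M$, with $x_j$ acting by $x_j+z$. The intertwiner exchanging the two groups of strands gives a homomorphism $M_z\circ N\to N\circ M_z$. We multiply it by $z^{-\beta\cdot\beta'}$ and call the result $R_{M,N}$. It is natural in $N$, and
\[
R_{M,N\circ N'}=(1\circ R_{M,N'})(R_{M,N}\circ1).
\]
Let $p(M,N)$ be the order of its pole at $z=0$, and $\mathbf r_{M,N}\colon M\circ N\to N\circ M$ its leading coefficient.

If $M$ and $N$ are simple, central elements of positive degree act on them by zero. So the composite of the $R$-matrices in the two directions is $\pm z^{-(\beta,\beta')}$. Hence
\begin{equation}\label{eq:unit}
p(M,N)+p(N,M)\geq(\beta,\beta'),\quad\text{and equality implies that $\mathbf r_{M,N}$ is invertible.}
\end{equation}

\begin{lemma}\label{lem:psi}
Let $M$ and $N$ be simple, and let $a$ be the largest exponent of $M$. Write $\langle a,a'\rangle=\sum_lc_la'_l$. Then $p(M,N)$ is the largest order of a pole at $z=0$ of the operators
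\[
\Psi(z)=\prod_t(z-x_t)^{-c_{k(t)}}
\]
on the nonzero spaces $e(a')N$. Here $t$ runs over the strands and $k(t)$ is the block of $t$.
\end{lemma}

\begin{proof}
Put $b=a+a'$. Let $B=B_{a,a'}\subseteq e(b)(M_z\circ N)$, and let $B'$ be the quotient of $e(b)(N\circ M_z)$ by all pieces other than $B_{a',a}$. In a smaller shuffle the strands of the first factor lie further to the left. Since $a$ is the largest exponent of $M$, it follows that $B$ is an $NH_b$-submodule and $B'$ an $NH_b$-quotient. Let $\kappa\colon B\to B'[z^{-1}]$ be induced by $R_{M,N}$.

We claim that some $\kappa$ has a pole of order $p(M,N)$. Let $I$ be the image of $\mathbf r_{M,N}$, and $b$ a maximal exponent of $I$. By Lemma~\ref{lem:gen} with $\theta=0$, the space $e(b)I$ is the image of $B/zB$. The same lemma applies to the quotient $I^*$ of $(N\circ M)^*\cong M\circ N$. It shows that no nonzero vector of $e(b)I$ is annihilated by $B/zB$. This duality extends $\C[z]$-linearly to $M_z$. On $B$ the eigenvalue $z$ occurs $a_k$ times among the $x_j$ of block $k$, while on the pieces other than $B_{a',a}$ these multiplicities are different. So $B$ annihilates those pieces. Thus $e(b)I$ embeds in $B'/zB'$, which proves the claim.

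It remains to compute $\kappa$. Let $s$ run over the strands of $M$ and $t$ over those of $N$, and put
\[
D_1=\prod_{\substack{i_{k(s)}=i_{k(t)}\\k(t)<k(s)}}(x_s-x_t),\quad
D_2=\prod_{\substack{i_{k(s)}\neq i_{k(t)}\\k(t)<k(s)}}Q_{i_{k(s)}i_{k(t)}}(x_s,x_t),\quad
D_3=\prod_{\substack{i_{k(s)}=i_{k(t)}\\k(t)>k(s)}}(x_s-x_t).
\]
Let $w$ and $w'$ be the shortest shuffles for $B$ and $B'$. Let $w''$ exchange the strands of $N$ and $M$ inside every block. Up to signs we have $\varphi_w(u\otimes v)=\tau_wD_1(u\otimes v)$ in $B$, and $\varphi_{w'}(v\otimes u)=\tau_{w'}D_3(v\otimes u)$ in $B'$. The $R$-matrix sends $\varphi_w(u\otimes v)$ to $\pm z^{-\beta\cdot\beta'}\varphi_{w''}\varphi_{w'}D_2(v\otimes u)$. Therefore
\[
\kappa\bigl(\tau_w(u\otimes v)\bigr)=\pm z^{-\beta\cdot\beta'}\varphi_{w''}\tau_{w'}D_1^{-1}D_2D_3(v\otimes u).
\]
The vectors $\tau_w(u\otimes v)$ generate $B$ over $NH_b$, and $\varphi_{w''}$ is invertible in $NH_b$. So $\kappa$ has the same pole order as $z^{-\beta\cdot\beta'}D_1^{-1}D_2D_3$.

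This expression is symmetric in each block, and $e(a)M$ is simple over $NH_a$. So we may put $x_s=z$. The exponent of $z-x_t$ then becomes $\beta_{i_{k(t)}}-c_{k(t)}$. Finally, $\prod_t(z-x_t)^{\beta_{i_{k(t)}}}$ is central and acts on $N$ by $z^{\beta\cdot\beta'}$.
\end{proof}

\begin{lemma}\label{lem:micro}
Let $X$ be general in $Z$, and let $f$ be a homogeneous polynomial which is symmetric in each block of $a$. Suppose that $f$ vanishes in $H^*(\Fl_a(X))$ when the variables of block $k$ are read as the Chern roots of the $k$-th layer. Then $f$ acts by zero on $e(a)L(Z)$.
\end{lemma}

\begin{proof}
Choose an orientation of the diagram, and let $V$ be its representation space, so that $\Lambda_\beta\subseteq T^*V$. For a word $\nu$, let $\pi_\nu\colon\widetilde V_\nu\to V$ be Lusztig's proper map from the smooth variety of representations with a composition series of type $\nu$. By \cite{VV11}, $R(\beta)$ is the equivariant Ext-algebra of $\mathcal L=\bigoplus_\nu\pi_{\nu*}\C$, and the $x_j$ act, up to sign, by the Chern classes of the layers. Moreover $\mathcal L=\bigoplus_{Z_1}\mathcal P_{Z_1}\otimes L(Z_1)$, with simple perverse sheaves $\mathcal P_{Z_1}$. By \cite[\S6.2]{KS97}, the singular support of $\mathcal P_Z$ contains $Z$.

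Stratify the maps $\pi_\nu$, so that $Z$ is the closure of the conormal bundle of a stratum $\Sigma$. Write $X=(x,\xi)$. Let $V_0$ be an affine subspace through $x$ complementary to $T_x\Sigma$. Let $\mu(\mathcal F)$ be the stalk at $x$ of the vanishing cycles of $\mathcal F|_{V_0}$ along $\xi$. For perverse $\mathcal F$ it is concentrated in one fixed degree, and it is nonzero if $Z$ lies in the singular support, \cite{GM88}. So extensions of positive degree between the $\mathcal P_{Z_1}$ induce zero maps. As a module, $\mu(\mathcal L)$ is therefore $\bigoplus\mu(\mathcal P_{Z_1})\otimes L(Z_1)$, and it contains $L(Z)$.

By properness, $e(\nu)\mu(\mathcal L)$ is the cohomology of a complex on $\pi_\nu^{-1}(x)$ supported on the critical points of $\xi\circ\pi_\nu$ in the smooth variety $\pi_\nu^{-1}(V_0)$. At a point of this fibre, the image of $d\pi_\nu$ contains $T_x\Sigma$, which $\xi$ annihilates. So at a critical point $\xi$ annihilates the whole image, and in particular all representations preserving the composition series. This means that $\xi$ preserves the series as well. The support thus consists of composition series of $X$. If $\nu$ is the word of $a$, it maps to $\Fl_a(X)$, and so $f$ acts by zero.
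\end{proof}

\begin{prop}\label{prop:commute}
If $Z$ and $Z'$ are generically orthogonal, then $\mathbf r_{L(Z),L(Z')}$ is an isomorphism.
\end{prop}

\begin{proof}
Take a general pair $(X,X')$, and put $h=\dim\Hom_\Pi(X,X')$ and $Y=Y_{\max}(X)$, of type $a$. On $\Fl_{a'}(X')$ we have a complex of vector bundles $K=K(Y,Y')$, with $Y'$ the universal flag. Its class is $\sum_lc_l[\mathcal G_l]$, where the $\mathcal G_l$ are the layers, and $d^1$ is surjective.

Choose a linear retraction from $\Hom_\C(X,X')$ onto $\Hom_\Pi(X,X')\cong\C^h$. Together with $d^0$, it embeds $K^0$ as a subbundle of $\ker d^1\oplus\C^h$. The quotient has class $h-[K]$ and rank $h-\langle a,a'\rangle$. So the Chern classes of $-[K]$ vanish above this degree. Up to signs, they are the coefficients of $z^{\langle a,a'\rangle}\Psi(z)$ as a series in $z^{-1}$.

Lemmas~\ref{lem:psi} and~\ref{lem:micro} now give $p(L(Z),L(Z'))\le h$. The same holds with $Z$ and $Z'$ exchanged, and we conclude by \eqref{eq:CB} and \eqref{eq:unit}.
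\end{proof}

\section{Stability conditions from extensions}\label{sec:stab}

For the rest of the paper $Z$ and $Z'$ are orthogonal. We may assume that the open sets $U\subseteq Z^\circ$ and $U'\subseteq Z'^\circ$ are stable under base change. Our goal in this section is to choose a form $\theta$ adapted to both components.

Let $\E$ and $\E'$ be the closures of $U$ and $U'$ under extensions. Then $\Ext^1_\Pi(\E,\E')=0$, and so the class $\E\oplus\E'$ of direct sums is closed under extensions. For a $\Pi$-module $E$, we define a form on the dimension vectors of $\A$ by
\[
\delta_E(e)=\langle a_{\max}(E),e\rangle .
\]
It is additive in $E$. By Lemma~\ref{lem:K}, the functor $H^1(Y_{\max}(E),-)$ is right exact on modules concentrated in positive degrees, and $\delta_E(N)=\dim H^0-\dim H^1$.

The next lemma adapts an argument of Asai and Iyama, \cite{AI24}.

\begin{lemma}\label{lem:add}
Let $E\in\E$ and $E'\in\E'$. Every $\Pi$-module has a flag which maximises both $\delta_E$ and $\delta_{E'}$.
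\end{lemma}

\begin{proof}
Let $Y_1$ and $Y_2$ be the smallest flags maximising $\delta_E$ and $\delta_{E'}$, respectively. Every nonzero quotient of $Y_1$ in $\A$ has $\delta_E>0$, so it receives a nonzero map from $Y_{\max}(E)$. Hence $(Y_1+Y_2)/Y_2$ has a filtration by quotients of $Y_{\max}(E)$.

By Lemma~\ref{lem:K}(3) we have $H^1(Y_{\max}(E'),Y_{\max}(E))=0$. So $H^1(Y_{\max}(E'),-)$ vanishes on $(Y_1+Y_2)/Y_2$, and $\delta_{E'}$ is nonnegative on it. Thus $Y_1+Y_2$ maximises $\delta_{E'}$. By symmetry it also maximises $\delta_E$.
\end{proof}

Let $\mathcal D$ be the finite set of dimension vectors which are bounded by $a_{\max}(Z)-a_{\min}(Z)$ or by $a_{\max}(Z')-a_{\min}(Z')$. We choose $E_0\in\E\oplus\E'$ such that $\delta_{E_0}$ has as few zeros in $\mathcal D$ as possible, and from now on we put
\[
\theta=\delta_{E_0}.
\]
Comparing $E_0$ with $E_0^{\oplus r}\oplus E$ for large $r$, we see that
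\begin{equation}\label{eq:generic}
\delta_E(e)=0\quad\text{for all $E\in\E\oplus\E'$ and all $e\in\mathcal D$ with $\theta(e)=0$.}
\end{equation}

\begin{prop}\label{prop:null}
Let $a$ be the type of a $\theta$-maximal flag of a module in $U\cup U'$. Then $\langle a,e\rangle=0$ for all $e\in\mathcal D$ with $\theta(e)=0$.
\end{prop}

\begin{proof}
Let $Y_0$ be such a flag, of a module $X$. Let $\mathcal M$ be the lattice spanned by the $a_{\max}(E)$ with $E\in\E\oplus\E'$. By \eqref{eq:generic} it is enough to show that $a\in\mathcal M$.

Call a flag $Y_1\supseteq Y_0$ of $X$ \emph{good} if its type lies in $\mathcal M$ and there is a surjection $\pi\colon Y_{\max}(E_1)\to Y_1$ with $E_1\in\E\oplus\E'$. The flag $Y_{\max}(X)$ is good. We show that a good flag $Y_1\neq Y_0$ properly contains another one, which finishes the proof.

Put $N=Y_1/Y_0$, so that $\theta(N)\le0$. There is $E_2\in\E\oplus\E'$ with $H^1(Y_{\max}(E_2),N)\neq0$. Indeed, if $\theta(N)<0$ we take $E_2=E_0$. If $\theta(N)=0$ we take $E_2=E_1$: then $\delta_{E_1}(N)=0$ by \eqref{eq:generic}, while $\pi$ gives a nonzero element of $H^0$.

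Write $Y=Y_{\max}(E_2)$, $Y'=Y_{\max}(E_1)$ and $Y''=\pi^{-1}(Y_0)$. A nonzero linear form on $H^1(Y,N)$ pulls back to a nonzero form on $H^1(Y,Y')$ whose restriction to $H^1(Y,Y'')$ is zero. By Lemma~\ref{lem:K}(3), it comes from an extension
\[
0\to E_2\to E_3\to E_1\to0
\]
whose class lifts to $H^1(Y'',Y)$ but not to $H^1(Y',Y)$. So $E_3$ has a flag which meets $E_2$ in $Y$ and maps onto $Y''$, but none which meets $E_2$ in $Y$ and maps onto $Y'$.

It follows that $Y_{\max}(E_3)$ is an extension of a flag $Y'''$ by $Y$, with $Y''\subseteq Y'''\subsetneq Y'$. The type of $Y'''$ is $a_{\max}(E_3)-a_{\max}(E_2)\in\mathcal M$. The flag $Y_3=\pi(Y''')$ is a quotient of $Y_{\max}(E_3)$, and $Y_1/Y_3\cong Y'/Y'''$. Hence $Y_3$ is good and properly contained in $Y_1$.
\end{proof}

\section{Families of stable factors}\label{sec:families}

We keep the form $\theta$ of the previous section, and prove that the faces $F_\theta(Z)$ and $F_\theta(Z')$ have independent directions. All semistable modules in this section have their dimension vectors in $\mathcal D$. By Proposition~\ref{prop:null}, the complexes $K(Y,N)$ that occur have Euler characteristic zero.

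\begin{lemma}\label{lem:factors}
Let $X,X_1,X_2\in U\cup U'$, and let $B$ be a stable module.
\begin{enumerate}
\item If $B$ is not a $\theta$-factor of $X$, then $K(Y,B)$ is exact for all $\theta$-maximal flags $Y$ of $X$, and $C(B,B')$ is exact for all $\theta$-factors $B'$ of $X$.
\item If $K(Y^+(X_1),B')$ is exact for all $\theta$-factors $B'$ of $X_2$, then $X_1$ and $X_2$ have no common $\theta$-factor.
\item A module in $U$ and a module in $U'$ have no common $\theta$-factor.
\item The modules in $U$ having $B$ as a $\theta$-factor form a proper closed subset. The same holds for $U'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:face}, $H^0(Y,B)$ and $H^2(Y,B)$ vanish, and hence so does $H^1(Y,B)$. Each $B'$ is the quotient of two $\theta$-maximal flags, so $C(B',B)$ is exact. Now apply \eqref{eq:CY}.

(2) Choose $\theta$-maximal flags $Y^+=Y^0\supset Y^1\supset\dots\supset Y^r=Y^-$ of $X_1$ with stable quotients. Suppose that $K(Y^j,B')$ is exact for all $\theta$-factors $B'$ of $X_2$. Then $Y^j/Y^{j+1}$ is not one of them. By (1), $C(Y^j/Y^{j+1},B')$ is exact for all $B'$, and therefore so is $K(Y^{j+1},B')$. The claim follows by induction.

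(3) Let $X\in U$ and $X'\in U'$, and put $Y=Y^+(X)$, $Y'=Y^+(X')$. Lemma~\ref{lem:K}(3) and \eqref{eq:face} give $H^1(Y,Y')=0$. For every $\theta$-maximal flag $Y''$ of $X'$, equation \eqref{eq:face} then shows that $H^1(Y,Y'/Y'')$ and $H^2(Y,Y'/Y'')$ vanish. So $K(Y,Y'/Y'')$ is exact. Hence $K(Y,B')$ is exact for all $\theta$-factors $B'$ of $X'$, and (2) applies.

(4) The subset is closed. Indeed, pairs of nested $\theta$-maximal flags form a projective family, and a semistable module of the same dimension vector as $B$ is isomorphic to $B$ exactly when it receives a nonzero map from $B$.

Next we claim that $K(Y,B')$ is exact for a fixed stable module $B'$ and general $Y\in\Y^+(Z)$. Work on the open set where $\dim H^0(Y,B')$ is minimal. Suppose that there is a nonzero map $f\colon Y\to B'$. It is surjective, and it extends to a local section of the vector bundle formed by the spaces $H^0$. Differentiating the equation $d^0f=0$ shows that $f_*Z^1(Y,Y)$ consists of coboundaries. By Lemma~\ref{lem:smooth} we get $H^1(Y,B')=0$. This contradicts the vanishing of the Euler characteristic, and the claim follows.

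If $B$ is a $\theta$-factor of some $X_2\in U$, we apply the claim to all $\theta$-factors of $X_2$. By (2), $B$ is not a $\theta$-factor of a general $X_1\in U$.
\end{proof}

Let $\Gamma(Z)$ be the real span of the differences of points of $F_\theta(Z)$. For any $X\in U$, it is spanned by the dimension vectors of the $\theta$-factors of $X$.

\begin{prop}\label{prop:indep}
We have $\Gamma(Z)\cap\Gamma(Z')=0$.
\end{prop}

\begin{proof}
\emph{Step 1: curves of stable modules.} By Lemma~\ref{lem:factors}(4) there are two modules in $U'$ without a common $\theta$-factor. Join them by an irreducible curve in the part of $\Y^+(Z')$ lying over $U'$. After passing to a finite cover and deleting finitely many points, we have a family $X'_t$ over a smooth curve, together with a family of composition series of $W(X'_t)$.

None of the resulting families of stable modules is constant. Otherwise, by the closedness in Lemma~\ref{lem:factors}(4), its member would be a $\theta$-factor of both modules we started with. By the projectivity of the framed moduli spaces, each family extends to a family of semistable modules over the smooth completion $\Delta$ of the curve.

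Each family thus sweeps out a complete curve in a moduli space of semistable modules, \cite{Kin94}. Let $\mathcal C_1,\dots,\mathcal C_q$ be the distinct curves obtained. For each $\mathcal C_j$ choose one family $\N_j$ sweeping it out, and let $e_j$ be its dimension vector.

Let $X'$ be a general member of the family $X_t'$. Each $\theta$-factor of $X'$ lies on exactly one curve $\mathcal C_i$, and it is not a composition factor of any member of $\N_j$ for $j\neq i$. Let $v_i>0$ be the number of $\theta$-factors on $\mathcal C_i$. Then
\[
a^+(Z')-a^-(Z')=\sum_iv_ie_i,
\]
and the $e_i$ span $\Gamma(Z')$.

\emph{Step 2: degrees.} For a bounded complex $K$ of vector bundles on $\Delta$ put $d(K)=\sum_k(-1)^{k+1}\deg K^k$. Suppose that $K$ is exact at the general point, and that the cohomology of all its fibres lies in degrees $k$ and $k+1$. Then $K$ is quasi-isomorphic to a generically invertible map of two bundles. Taking the determinant, we get $(-1)^kd(K)\geq0$, with equality only if all fibres are exact.

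The number $d_j(a)=d(K(Y,\N_j))$ is a linear function of the type $a$ of $Y$. All but finitely many members of $\N_j$ are stable and are not $\theta$-factors of $X'$. By Lemma~\ref{lem:factors}(1), $K(Y,\N_j)$ is therefore exact at the general point, for every $\theta$-maximal flag $Y$ of $X'$.

By \eqref{eq:face}, the fibres have cohomology in degrees $0,1$ for $Y=Y^+$, and in degrees $1,2$ for $Y=Y^-$. Hence
\begin{equation}\label{eq:signs}
d_j(a^+(Z'))\geq0\geq d_j(a^-(Z')),\qquad\text{and so}\qquad\sum_iv_i\,d_j(e_i)\geq0 .
\end{equation}
If $B$ is a $\theta$-factor of $X'$ on $\mathcal C_i$ and $i\neq j$, then the fibres of $C(B,\N_j)$ have cohomology in degrees $1,2$ only, by \eqref{eq:CY}. Thus $d_j(e_i)\le0$, and equality implies that all these fibres are exact.

\emph{Step 3: the matrix $(d_j(e_i))$ is invertible.} This is a variant of Vinberg's argument for Cartan matrices, see \cite[Chapter 4]{Kac}. Suppose that $\sum_iu_id_j(e_i)=0$ for all $j$, with some $u_i>0$. Let $\lambda$ be the maximum of the $u_i/v_i$, and $J$ the set of indices where it is attained. For $j\in J$ we have
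\[
0\le\lambda\sum_iv_i\,d_j(e_i)=\sum_{i\notin J}(\lambda v_i-u_i)\,d_j(e_i)\le0 .
\]
So $d_j(e_i)=0$ for all $i\notin J$, and $d_j(a^+(Z'))=0$ by \eqref{eq:signs}.

Go down a composition series of $W(X')$, starting from $Y^+$. Let $B=Y/Y'$ be the first factor which lies on a curve $\mathcal C_j$ with $j\in J$. By Step 2, all fibres of $K(Y^+,\N_j)$ are exact, and so are all fibres of $C(B',\N_j)$ for the earlier factors $B'$. Hence all fibres of $K(Y,\N_j)$ are exact. But $B$ is a member of $\N_j$ and $\Hom(Y,B)\neq0$, a contradiction.

\emph{Step 4: comparison with $Z$.} All but finitely many members of the $\N_j$ are $\theta$-factors of modules in $U'$. By Lemma~\ref{lem:factors}(3) and (4), a general $X\in U$ has no $\theta$-factor which is a composition factor of any member of any $\N_j$. By Lemma~\ref{lem:factors}(1), $K(Y,\N_j)$ is then exact at every point, for every $\theta$-maximal flag $Y$ of $X$. So all $d_j$ vanish on $\Gamma(Z)$. By Step 3, the only element of $\Gamma(Z')$ on which they all vanish is $0$.
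\end{proof}

\section{Products of simple modules}\label{sec:main}

We can now put the pieces together. Write $L=L(Z)$ and $L'=L(Z')$. By Proposition~\ref{prop:commute} we have $L\circ L'\cong L'\circ L$, so this module is self-dual. In particular its simple quotients and its simple submodules agree up to isomorphism.

We use the following fact, \cite[\S3.1]{KKKO18}. If $L$ is simple, and $S\to L\circ L'$ and $M\circ L\to N$ are nonzero homomorphisms, then the composite
\begin{equation}\label{eq:KKKO}
M\circ S\to M\circ L\circ L'\to N\circ L'
\end{equation}
is nonzero.

\begin{lemma}\label{lem:survive}
Every simple submodule $S$ of $L\circ L'$ has an exponent in $F_\theta(Z)+F_\theta(Z')$.
\end{lemma}

\begin{proof}
For a form $\delta$ and a module $N$, let $\delta[N]$ be the maximum of $\delta$ on the exponents of $N$. We have to show that $\theta[S]=\theta[L]+\theta[L']$.

Write $E_0=E\oplus E'$ with $E\in\E$ and $E'\in\E'$. By Lemma~\ref{lem:add} and Proposition~\ref{prop:poly}, we have $\theta[N]=\delta_E[N]+\delta_{E'}[N]$ for every simple module $N$. Since $S$ also embeds in $L'\circ L$, the roles of $Z$ and $Z'$ are symmetric. So it is enough to prove
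\[
\delta_E[S]=\delta_E[L]+\delta_E[L'].
\]

Put $a=a_{\max}(E)$. By Lemma~\ref{lem:through}, the module $E^{\oplus r}$ lies in a component $Z_r$ with $a_{\max}(Z_r)=ra$. This component is generically orthogonal to $Z'$. So for $M_r=L(Z_r)$, the map $\mathbf r_{M_r,L'}$ is an isomorphism by Proposition~\ref{prop:commute}. By \eqref{eq:KKKO}, the map $(1\circ\mathbf r_{M_r,L'})(\mathbf r_{M_r,L}\circ1)$ is nonzero on $M_r\circ S$. Hence
\[
p(M_r,S)=p(M_r,L)+p(M_r,L').
\]

Now fix a simple module $N$. On $e(a')N$, the operator of Lemma~\ref{lem:psi} for $M_r$ is $z^{-r\langle a,a'\rangle}$ times a series in $z^{-1}$ with constant term $1$. The coefficient of $z^{-j}$ is a polynomial of degree $j$ in the $x_t$. It vanishes on $N$ once $j$ exceeds a bound which does not depend on $r$. So $p(M_r,N)/r$ converges to the maximum of $\langle a,a'\rangle$ over the exponents $a'$ of $N$.

On types, $\langle a,-\rangle$ and $\delta_E$ differ by a linear function of the dimension vector. Dividing by $r$ and passing to the limit gives the required equality.
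\end{proof}

\begin{thm}\label{thm:main}
Let $Z$ and $Z'$ be components, and suppose that there are dense open subsets $U\subseteq Z$ and $U'\subseteq Z'$ with $\Ext^1_\Pi(X,X')=0$ for all $X\in U$ and $X'\in U'$. Then $L(Z)\circ L(Z')$ is simple, and isomorphic to $L(Z\oplus Z')$.
\end{thm}

\begin{proof}
Let $S$ be a simple quotient of $L\circ L'$. By Lemma~\ref{lem:survive} it has an exponent in $F_\theta(Z)+F_\theta(Z')$. Let $b$ be a maximal one. We apply Lemma~\ref{lem:gen} to $S$ twice, as a quotient of $L\circ L'$ and as a quotient of $L'\circ L$. This gives
\[
b=a^+(Z)+a'=a+a^+(Z'),\qquad a\in F_\theta(Z),\quad a'\in F_\theta(Z').
\]
So $a^+(Z)-a=a^+(Z')-a'$ lies in $\Gamma(Z)\cap\Gamma(Z')$, which is zero by Proposition~\ref{prop:indep}. Thus $b=a^+(Z)+a^+(Z')$.

This is a vertex of $P(Z)+P(Z')$, so its coefficient in $\ch L\cdot\ch L'$ is $1$. Hence exactly one composition factor $S_0$ of $L\circ L'$ has the exponent $b$, and it occurs once. Every simple quotient of $L\circ L'$ is isomorphic to $S_0$, and so is every simple submodule. Since $S_0$ occurs only once, a simple submodule splits off. Its complement has no simple quotient, so it is zero.

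Finally, the largest exponent of $L\circ L'$ is $a_{\max}(Z)+a_{\max}(Z')=a_{\max}(Z\oplus Z')$.
\end{proof}

Let $b_Z$ be the dual canonical basis element labelled by $Z$. It is the class of $L(Z)$, \cite{VV11}.

\begin{cor}\label{cor:basis}
Let $Z_1,\dots,Z_r$ be components such that $Z_i$ and $Z_j$ are orthogonal for $i\neq j$. Then $b_{Z_1}\cdots b_{Z_r}$ equals $b_{Z_1\oplus\dots\oplus Z_r}$ up to a power of $q$.
\end{cor}

\begin{proof}
Direct sums of modules from given dense open subsets of $Z_1,\dots,Z_{r-1}$ contain a dense open subset of $Z_1\oplus\dots\oplus Z_{r-1}$. So this component is orthogonal to $Z_r$, and we use induction.
\end{proof}

In type $A$, the components also label irreducible representations $\pi(Z)$ of general linear groups over a non-archimedean local field. Their classes multiply under parabolic induction as the $b_Z$ do at $q=1$, see \cite[\S3]{LM}. This gives the following.

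\begin{cor}
If $Z$ and $Z'$ are orthogonal components of type $A$, then $\pi(Z)\times\pi(Z')$ is irreducible.
\end{cor}

We finally return to the Grassmannian of $k$-planes in $\C^n$ and its cluster category $\operatorname{CM}(B)$. By \cite[\S4]{JKS16}, there is a functor from $\operatorname{CM}(B)$ onto the category of $\Pi$-modules of type $A_{n-1}$ with socle at the vertex $k$, and it preserves $\Ext^1$. As in \cite{GLS08}, the degree $r$ part of the homogeneous coordinate ring embeds in the coordinate ring of the unipotent group. Its image is spanned by the $b_Z$ for which the general module of $Z$ has its socle at $k$, of dimension at most $r$. We write $b_{Z,r}$ for the corresponding element of degree $r$. Corollary~\ref{cor:basis} then reads as follows.

\begin{cor}
Consider two families of modules in $\operatorname{CM}(B)$, of ranks $r$ and $r'$, whose images fill dense open subsets of components $Z$ and $Z'$. If $\Ext^1_B(M,M')=0$ for all members $M$ of the first family and $M'$ of the second, then $b_{Z,r}\,b_{Z',r'}=b_{Z\oplus Z',r+r'}$.
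\end{cor}

\begin{rmk}
If $Z$ is rigid, we may take its open orbit for $U$, and orthogonality is the same as generic orthogonality. So Theorem~\ref{thm:main} contains the rigid cases recalled in the introduction. Example~\ref{ex:leclerc} shows that generic orthogonality is not enough in general. We do not prove the converse of Theorem~\ref{thm:main}, namely that two components whose product is simple must be orthogonal.
\end{rmk}

\end{document}
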